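\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{tikz-cd}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\bW{\mathbf{W}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\CC{\mathbb{C}}
\newcommand\DD{\mathbb{D}}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\bdim}{bdim}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
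\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Rouquier dimension and kernels in wrapped Floer theory]
{Rouquier dimension and kernels in wrapped Floer theory\\ \vspace{3mm}
{\footnotesize -- Degenerating the diagonal --}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the wrapped Fukaya category of any Weinstein manifold or Weinstein pair of dimension $2n$ has Rouquier dimension at most $n$. This sharp bound is the symplectic counterpart of Orlov's conjecture. Bai and C\^ot\'e had obtained it for polarizable pairs with $n\le 3$. The proof resolves the kernel of the identity functor by product kernels that depend on a parameter $t$, with an error bounded by a fixed power of $t$. It follows that Orlov's conjecture holds for every variety with a Weinstein mirror of the expected dimension, for every rational surface with an anticanonical cycle, and for all products of these.
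\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and background}
This paper is about the number of cones needed to generate a wrapped Fukaya category. The Rouquier dimension \cite{Rouquier} of a triangulated category is the least $d$ for which some object generates all others by $d$ cones, with finite sums, shifts and retracts allowed freely. Rouquier showed that
\begin{equation}\label{eq:lower}
\Rdim D^b\Coh(Y)\ \ge\ \dim Y
\end{equation}
for every reduced separated scheme $Y$ of finite type over a field \cite[Section 7]{Rouquier}. Orlov \cite{Orlov} conjectured that equality holds when $Y$ is smooth and quasi-projective, and proved this for curves. The conjecture is also known for toric varieties \cite{FH,HHL1} and for certain blow-ups of projective spaces \cite{Pirozhkov}, among other cases.

Homological mirror symmetry matches many varieties of dimension $n$ with Weinstein pairs $(X,H)$ of real dimension $2n$, so that $D^b\Coh(Y)\simeq\Perf\cW(X,H)$. Orlov's conjecture then leads to a question that makes sense whether or not there is a mirror:
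\begin{center}
\emph{Is $\Rdim\Perf\cW(X,H)\le n$ for every Weinstein pair of dimension $2n$?}
\end{center}
Bai and C\^ot\'e \cite{BC} began the study of this invariant. Using the arborealization theorem of \'Alvarez-Gavela, Eliashberg and Nadler \cite{AGEN}, they proved for \emph{polarizable} pairs that it is at most $n$ when $n\le3$, and at most $2n-3$ when $n>3$. To our knowledge these are the best previous bounds that depend only on the dimension. There are also bounds in terms of other geometric data, such as the number of critical values of a Lefschetz fibration, due to Bai--C\^ot\'e and to Hanlon--Hicks--Lazarev \cite{HHL2}.

Our starting point is the work of Kuo and Li \cite{KL} on duality and kernels. They combine duality with K\"unneth formulae to turn functors between categories of sheaves or microsheaves into kernels on a product. The identity functor then becomes an object, which can be taken apart one factor at a time. They observe that the same formalism applies to wrapped Fukaya categories.

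A resolution of the identity kernel by product kernels bounds the Rouquier dimension \cite{Rouquier,BF}. It is natural to build one by induction, using a Lefschetz fibration and the K\"unneth formula. Done directly, each step costs two cones, one for the base and one for the thimbles, and this gives $2n$. We show that the second cone can be avoided if the product kernels are allowed to degenerate in a one-parameter family.

\subsection{Results and corollaries}
Fix a field $k$. Wrapped Fukaya categories are those of \cite{GPS}, over $k$. They may be graded by $\ZZ/2$ or, when grading data exist, by $\ZZ$. A Weinstein pair $(X,H)$ is a finite type Weinstein manifold $X$ with a possibly empty Weinstein hypersurface $H\subseteq\partial_\infty X$.

\begin{theorem}\label{thm:main}
For every Weinstein pair $(X,H)$ with $\dim X=2n$,
\[
\Rdim\Perf\cW(X,H)\ \le\ n .
\]
\end{theorem}

No polarization is assumed. The bound is attained for every $n$: the category $\Perf\cW(T^*T^n)$ is $D^b\Coh(\mathbb G_m^n)$, to which \eqref{eq:lower} applies.

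The induction is carried by a finer invariant of a compactly generated category $\cB$, which we call its \emph{border dimension} $\bdim\cB$ (Definition \ref{def:bdim}). Roughly, $\bdim\cB\le d$ if there is a $\delta$ such that, for every $N$, multiplication by $t^\delta$ on the identity kernel over $k[t]/t^N$ factors through a complex of $d+1$ product kernels. The terms of the complex must lift to $k[t]$, but the maps between them need not.

\begin{theorem}\label{thm:formal}
Let $\cB$ and $\cC$ be compactly generated categories.
\begin{enumerate}
\item $\Rdim\cB^c\le\bdim\cB$.
\item $\bdim(\cB\otimes\cC)\le\bdim\cB+\bdim\cC$.
\item Let $p:\cB\to\cC$ preserve colimits and compact objects. Suppose that its right adjoint is fully faithful, or that it has a section preserving colimits and compact objects. Then $\bdim\cC\le\bdim\cB$.
\end{enumerate}
\end{theorem}

An object $V\in\cB$ is \emph{proper} if $\Hom(c,V)$ has finite-dimensional total cohomology for all compact $c$. A sequence of proper objects determines a directed category $\Dir(\cB;V_1,\dots,V_m)$, in the way that vanishing cycles determine a Fukaya--Seidel category (Definition \ref{def:dir}). The following estimate is the heart of the paper.

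\begin{theorem}\label{thm:directed}
For any proper objects $V_1,\dots,V_m$ of a compactly generated category $\cB$,
\[
\bdim\Dir(\cB;V_1,\dots,V_m)\ \le\ \bdim\cB+1 .
\]
\end{theorem}

We prove Theorem \ref{thm:formal} in Section \ref{sec:kernels} and Theorem \ref{thm:directed} in Section \ref{sec:directed}. Both proofs are algebraic. Symplectic geometry enters in Section \ref{sec:fukaya}, through the existence of Lefschetz fibrations \cite{GP} and the structural results of \cite{GPS}.

For the consequences in algebraic geometry take $k=\CC$. A variety will mean a reduced separated scheme of finite type.

\begin{corollary}\label{cor:orlov}
Let $\mathfrak O$ be the smallest class of varieties with the following properties.
\begin{enumerate}
\item It contains $Y$ if $D^b\Coh(Y)\simeq\Perf\cW(X,H)$ for a Weinstein pair with $\dim X=2\dim Y$.
\item It contains every smooth connected projective variety that has a full exceptional collection and an anticanonical divisor belonging to $\mathfrak O$.
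\item It is closed under products.
\end{enumerate}
Then $\Rdim D^b\Coh(Y)=\dim Y$ for all $Y\in\mathfrak O$.
\end{corollary}

For example, $\mathfrak O$ contains the toric boundary of every smooth toric Fano variety, by the mirror theorem of Gammage and Shende \cite{GS}. Condition (2) does not ask for a mirror of the variety itself, and this gives the following.

\begin{corollary}\label{cor:surfaces}
Let $Y_1,\dots,Y_r$ be smooth projective rational surfaces, each with an anticanonical divisor that is a cycle of rational curves. Then Orlov's conjecture holds for $Y_1\times\dots\times Y_r$.
\end{corollary}

Each factor could be, for instance, the blow-up of $\mathbb P^2$ at any number of smooth points of a nodal cubic. Bai and C\^ot\'e \cite{BC} treated certain log Calabi--Yau surfaces through their mirrors. Here the complex structure and the number of factors are arbitrary.

\begin{remark}
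Several ideas in the proof come from elsewhere. The kernel $S^+$ of Section \ref{sec:directed} is a version of the wrap-once functor of \cite{KLsph,KL,KLcy}. To compute it we pass from the standard duality to the linear one, an elementary instance of the comparison of dualities in \cite{KL}. Reduction modulo $t^N$ is modelled on the doubling construction \cite{Guillermou,NS,KL}, with $t$ in the role of the continuation map. The tolerance $t^\delta$, and the word ``border'', are borrowed from approximate bilinear algorithms \cite{Bini}. Approximate generation in a metric sense is studied for filtered Fukaya categories in \cite{ABC,GVZ}.
\end{remark}

\section{Kernels and generation}\label{sec:kernels}

In this section we define the border dimension and prove Theorem \ref{thm:formal}.

Let $\cV$ be the derived $\infty$-category of complexes of $k$-vector spaces, graded by $\ZZ$ or by $\ZZ/2$. A compactly generated category is understood to be stable, presentable and $\cV$-linear, and $\cB^c$ denotes its compact objects. All functors and tensor products are derived. We call a functor \emph{compact} if it preserves colimits and compact objects. The right adjoint $f^r$ of a compact functor $f$ preserves colimits.

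\subsection{Rouquier dimension}
For $G\in\cB^c$, let $\langle G\rangle_1$ consist of the retracts of finite sums of shifts of $G$. Let $\langle G\rangle_{d+1}$ consist of the retracts of extensions of an object of $\langle G\rangle_1$ by an object of $\langle G\rangle_d$. Then $\Rdim\cB^c$ is the least $d$ such that $\cB^c=\langle G\rangle_{d+1}$ for some $G$. Infinite sums do no harm, by the following result.

\begin{lemma}[{\cite[Proposition 2.2.4]{BVdB}}]\label{lem:bvdb}
Let $c,G\in\cB^c$. Suppose that $c$ is a retract of an object having a filtration with $d+1$ graded pieces, each a possibly infinite sum of shifts of summands of $G$. Then $c\in\langle G\rangle_{d+1}$.
\end{lemma}

\subsection{Duality and the K\"unneth product}
We use the formalism of \cite[Chapter 1]{GR} and \cite[Sections 3.1 and 4.2]{KL}. A compactly generated category $\cB$ is dualizable, with dual $\cB^\vee=\Fun^L(\cB,\cV)$. The compact objects of $\cB^\vee$ are the \emph{standard duals} $c^\vee=\Hom(c,-)$ of the compact objects of $\cB$. The category of kernels is
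\[
\Ker(\cB):=\cB^\vee\otimes\cB\ \simeq\ \Fun^L(\cB,\cB),
\]
where $E\boxtimes E'$ acts by $c\mapsto E(c)\otimes E'$. We write $\Delta_\cB$ for the kernel of the identity. Two operations on kernels will be used.

First, a compact functor $f:\cB\to\cC$ induces
\[
f_!:\Ker(\cB)\to\Ker(\cC),\qquad f_!K=f\circ K\circ f^r .
\]
It is the tensor product of $f$ with the compact functor $\cB^\vee\to\cC^\vee$, $c^\vee\mapsto(fc)^\vee$.

Second, $(\cB\otimes\cC)^\vee=\cB^\vee\otimes\cC^\vee$, so there is a K\"unneth product
\[
\boxtimes:\Ker(\cB)\times\Ker(\cC)\to\Ker(\cB\otimes\cC),
\qquad \Delta_\cB\boxtimes\Delta_\cC=\Delta_{\cB\otimes\cC}.
\]

\subsection{Kernels with a parameter}
Put $R=k[t]$ and $R_N=k[t]/t^N$, with $t$ in degree zero. Let $\cB_R$ be the category of $R$-modules in $\cB$. Its compact objects form the thick subcategory generated by the objects $c\otimes R$ with $c\in\cB^c$.

Let $\Ker_N(\cB)$ be the category of $R_N$-modules in $\Ker(\cB)$. A kernel $K\in\Ker(\cB)$ gives an object $K_N=K\otimes R_N$ of $\Ker_N(\cB)$, and so does a kernel $P\in\Ker(\cB)_R$, by $\overline P=P\otimes_RR_N$. We extend $f_!$ to an $R_N$-linear functor. On the categories $\Ker_N$, the product $\boxtimes$ is always taken relative to $R_N$.

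\begin{definition}\label{def:length}
An object of $\Ker_N(\cB)$ is \emph{decomposable} if it is a finite direct sum of objects
\[
\overline{E\boxtimes_RE'},\qquad E\in(\cB^\vee)_R\ \text{ and }\ E'\in\cB_R\ \text{ compact}.
\]
An object $K$ has \emph{length at most $d$} if there is a sequence $0=K^{-1}\to K^0\to\dots\to K^d=K$ whose successive cones are decomposable. A morphism $u:K\to K'$ in $\Ker_N(\cB)$ is \emph{$\delta$-split} if there is a morphism $s:K'\to K$ with $us\simeq t^\delta\cdot\id_{K'}$.
\end{definition}

Note that shifts of decomposable objects are decomposable.

\begin{definition}\label{def:bdim}
We say that $\bdim\cB\le d$ if there is an integer $\delta\ge0$ with the following property. For every $N\ge1$ there is a $\delta$-split morphism $K\to(\Delta_\cB)_N$ with $K$ of length at most $d$.
\end{definition}

It is essential that $\delta$ is independent of $N$. The kernel $K$ may depend on $N$ in any way.

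\begin{lemma}\label{lem:calculus}
Fix $N\geq 1$.
\begin{enumerate}
\item For a compact functor $f$, the functor $f_!$ preserves decomposable objects, objects of length at most $d$, and $\delta$-split morphisms.
\item If $L$ and $K$ have filtrations of lengths $e$ and $d$ as in Definition \ref{def:length}, then $L\boxtimes K$ has one of length $e+d$, whose bottom term is $L^0\boxtimes K^0$.
\item The composite or the K\"unneth product of a $\delta$-split and a $\delta'$-split morphism is $(\delta+\delta')$-split. A base change of a $\delta$-split morphism is $\delta$-split.
\item If $t^\delta$ acts by zero on $\fib(u)$, then $u$ is $\delta$-split.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The functor $f_!$ is exact and $R_N$-linear, and it is induced by a tensor product of two compact functors.

(2) We have
\[
\overline{E_1\boxtimes_RE_1'}\ \boxtimes\ \overline{E_2\boxtimes_RE_2'}
=\overline{(E_1\boxtimes_RE_2)\boxtimes_R(E_1'\boxtimes_RE_2')},
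\]
so products of decomposable objects are decomposable. The product filtration $\colim_{a+b\le p}L^a\boxtimes K^b$ has graded pieces $\bigoplus_{a+b=p}\operatorname{gr}^aL\boxtimes\operatorname{gr}^bK$.

(3) For the first assertion, compose or multiply the two maps $s$. For the second, let $u:K\to K'$ and $s$ be as in Definition \ref{def:length}, and let $q:K''\to K'$ be any morphism. Since $usq\simeq q\,t^\delta$, the pair $(sq,t^\delta)$ defines a map $K''\to K\times_{K'}K''$ lifting $t^\delta$.

(4) The connecting map $K'\to\fib(u)[1]$ is killed by $t^\delta$. Hence $t^\delta\cdot\id_{K'}$ lifts along $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
(1) Suppose $\bdim\cB\le d$. Take $\delta$ as in Definition \ref{def:bdim}, put $N=\delta+1$, and choose $K\to(\Delta_\cB)_N$ accordingly. Let $\overline{E_\alpha\boxtimes_RE_\alpha'}$ be the finitely many summands of the graded pieces of $K$. Forgetting the action of $R$, define
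\[
G=\bigoplus_\alpha\ \bigoplus_{a=1}^N\ E'_\alpha\otimes_RR/t^a\ \in\ \cB .
\]
This object is compact, because $-\otimes_RR/t^a$ sends $c\otimes R$ to $c^{\oplus a}$.

Let $c\in\cB^c$. Evaluating kernels on $c$ shows that $t^\delta:c\otimes R_N\to c\otimes R_N$ factors through $K(c)$. Precompose with the inclusion of $c\otimes1$, and postcompose with the projection to the coefficient of $t^\delta$. The result is $\id_c$, so $c$ is a retract of $K(c)$ in $\cB$.

The object $K(c)$ has a filtration with $d+1$ graded pieces. They are finite sums of the objects $C_\alpha\otimes_RE'_\alpha$, where $C_\alpha=E_\alpha(c)\otimes_RR_N$. Regard $C_\alpha$ as a complex of $R$-modules. Since $R$ is hereditary, $C_\alpha$ is isomorphic to the sum of its shifted cohomology modules. These modules are killed by $t^N$, so by Pr\"ufer's theorem they are direct sums of modules $R/t^a$ with $a\le N$. Thus $C_\alpha\otimes_RE'_\alpha$ is a sum of shifts of summands of $G$. Lemma \ref{lem:bvdb} gives $c\in\langle G\rangle_{d+1}$.

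(2) Apply Lemma \ref{lem:calculus}(2) and (3) to $\Delta_\cB\boxtimes\Delta_\cC$.

(3) By Lemma \ref{lem:calculus}(1) and (3), it is enough to show that the counit $p_!\Delta_\cB=pp^r\to\Delta_\cC$ has a section. If $p^r$ is fully faithful, the counit is invertible. If $pi\simeq\id$ with $i$ compact, then the composite $p\,i\,i^rp^r\to pp^r\to\Delta_\cC$ is the counit of $pi$, which is invertible.
\end{proof}

\section{The diagonal of a directed category}\label{sec:directed}

We now prove Theorem \ref{thm:directed}. The K\"unneth product reduces it to a statement about one kernel on the $A_m$ quiver, which we then degenerate explicitly.

\subsection{Directed categories and the wrap-once kernel}
Let $[m]=\{1<\dots<m\}$ and $\cA=\Fun([m],\cV)$. An object of $\cA\otimes\cB$ is a tower $M_1\to\dots\to M_m$ in $\cB$, and we set $M_{m+1}=0$. Let $D_a\in\cA$ be the simple object supported at $a$, so that
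\[
\Hom(D_a,M)=\fib(M_a\to M_{a+1})\qquad\text{for }M\in\cA .
\]
Let $\sigma:\cV^m\to\cA$ be the compact functor $(U_a)_a\mapsto\bigoplus_aU_a\otimes D_a$.

\begin{definition}\label{def:dir}
For proper objects $V_1,\dots,V_m\in\cB$, set
\[
\Dir(\cB;V_1,\dots,V_m)=(\cA\otimes\cB)\times_{\cB^m}\cV^m ,
\]
where the functors to $\cB^m$ are $\sigma^r\otimes\id$ and $(U_a)_a\mapsto(U_a\otimes V_a)_a$. An object is thus a tower $M$ in $\cB$, together with complexes $U_a$ and isomorphisms $\fib(M_a\to M_{a+1})\simeq U_a\otimes V_a$.
\end{definition}

Since $V_a$ is proper, the functor $U\mapsto U\otimes V_a$ has a compact left adjoint $\phi_a:\cB\to\cV$. On compact objects it is $\phi_a(c)=\Hom(c,V_a)^*$. Conversely, every compact functor $\phi_a:\cB\to\cV$ arises in this way, from $V_a=\phi_a^r(k)$.

A pushout along compact functors is compactly generated, its structure functors are compact, and it is computed as the pullback along the right adjoints \cite[Sections 5.5.3 and 5.5.7]{Lurie}. So the categories of Definition \ref{def:dir} are exactly the pushouts
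\begin{equation}\label{eq:pushout}
\begin{tikzcd}
\cB^m\arrow[r,"\sigma\otimes\id"]\arrow[d,"(\phi_a)_a"']&\cA\otimes\cB\arrow[d,"j"]\\
\cV^m\arrow[r,"\theta"]&\cC
\end{tikzcd}
\end{equation}
with $\phi_1,\dots,\phi_m$ compact functors.

Put $\beta=\sigma\sigma^r=\bigoplus_aD_a^\vee\boxtimes D_a$. We define the \emph{wrap-once kernel} $S^+\in\Ker(\cA)$ as the cone of the counit:
\begin{equation}\label{eq:wrap}
\beta\longrightarrow\Delta_\cA\longrightarrow S^+\xrightarrow{\ \kappa\ }\beta[1].
\end{equation}
Similarly, put $\Theta=\theta\theta^r\in\Ker(\cC)$. It is a sum of $m$ kernels of the form $c^\vee\boxtimes c$ with $c$ compact, so $\Theta_N$ is decomposable.

\begin{lemma}\label{lem:triangle}
For the pushout \eqref{eq:pushout} there is an exact triangle
\[
\Theta\longrightarrow\Delta_\cC\longrightarrow j_!(S^+\boxtimes\Delta_\cB)\xrightarrow{\ \partial\ }\Theta[1]
\]
in which $\partial$ factors through $j_!(\kappa\boxtimes\id)$.
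\end{lemma}

\begin{proof}
The counits of the functors in \eqref{eq:pushout} give a commutative square
\[
\begin{tikzcd}
j_!(\beta\boxtimes\Delta_\cB)\arrow[r]\arrow[d]&j_!(\Delta_\cA\boxtimes\Delta_\cB)\arrow[d]\\
\Theta\arrow[r]&\Delta_\cC .
\end{tikzcd}
\]
Evaluate it on $x\in\cC$ and apply $\Hom(-,y)$. By adjunction we obtain the square that computes $\Hom_\cC(x,y)$ from the morphism complexes in $\cA\otimes\cB$, $\cV^m$ and $\cB^m$. That square is cartesian, because $\cC$ is the pullback along the right adjoints. So the square of kernels is a pushout. Its two rows therefore have the same cone, and the connecting map of the lower row factors through that of the upper row.
\end{proof}

\subsection{Degenerating the wrap-once kernel}
The next proposition resolves $S^+$ in one step. What matters is its last clause: the bottom term of the resolution is annihilated by $\kappa$.

\begin{proposition}\label{prop:key}
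For every $N\ge1$ there are a kernel $L\in\Ker_N(\cA)$, with a filtration $L^0\to L^1=L$ as in Definition \ref{def:length}, and an $m$-split morphism $g:L\to S^+_N$, such that the composite
\[
L^0\longrightarrow L\xrightarrow{\ g\ }S^+_N\xrightarrow{\ \kappa\ }\beta_N[1]
\]
is null-homotopic.
\end{proposition}

\begin{proof}
We work with $\ZZ$-gradings. The $\ZZ/2$-graded statement follows by extension of scalars.

\smallskip\noindent\emph{Step 1: change of duality.}
We have $\cA^\vee=\Fun([m]^{op},\cV)$, so kernels are diagrams indexed by $(i,l)\in[m]^{op}\times[m]$. Write $e=l-i$. Then $|e|<m$, and the generating arrows $(i,l)\to(i-1,l)$ and $(i,l)\to(i,l+1)$ raise $e$ by one.

The standard dual $M\mapsto M^\vee$ and the pointwise linear dual $M\mapsto M^*$ are both equivalences from $(\cA^c)^{op}$ to $(\cA^\vee)^c$. Hence there is an autoequivalence $\mathbb S$ of $\cA^\vee$ with $\mathbb S(M^\vee)=M^*$; it is the Serre functor. The autoequivalence $\mathbb S\otimes\id$ preserves all the notions in Definition \ref{def:length}. We may therefore apply it to \eqref{eq:wrap} and prove the proposition for the resulting triangle.

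Let $\Pi_l\in\cA$ be the projective object that equals $k$ at the vertices $i\ge l$ and vanishes elsewhere. The $l$-th column of $\Delta_\cA$ is the functor $M\mapsto M_l$, which is $\Pi_l^\vee$. So $\Delta_\cA$ becomes the diagram $\Omega$ with columns $\Pi_l^*$. Explicitly,
\[
\Omega(i,l)=\begin{cases}k,&e\le0,\\0,&e>0,\end{cases}
\]
with identity maps between nonzero entries. The summand $D_a^\vee\boxtimes D_a$ of $\beta$ becomes the simple diagram at $(a,a)$, and the counit is nonzero on it. After rescaling the summands, $\beta\to\Delta_\cA$ thus becomes the inclusion of the subdiagram of $\Omega$ supported on $e=0$. We keep the names $\beta$ for this subdiagram and $S^+$ for $\Omega/\beta$.

\smallskip\noindent\emph{Step 2: a chain of lattices.}
For $0\le r\le N$, define a diagram of $R$-submodules of $k(t)$ by
\[
P_r(i,l)=t^{-re}R ,
\]
with inclusions as structure maps. It is the product over $R$ of the diagrams $i\mapsto t^{ri}R$ and $l\mapsto t^{-rl}R$, which are compact. So $\overline{P_r}$ is decomposable.

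For $r<N$ put $Q_r=t^mP_r$. It is isomorphic to $P_r$, and it lies in $P_r\cap P_{r+1}$ because $|e|<m$. Set
\[
P=\bigoplus_{r=0}^NP_r,\qquad Q=\bigoplus_{r=0}^{N-1}Q_r,\qquad \Sigma=P_0+\dots+P_N ,
\]
where the last sum is taken inside $k(t)$. Then
\begin{equation}\label{eq:sigma}
\Sigma(i,l)=\begin{cases}R,&e\le0,\\t^{-Ne}R,&e\ge0.\end{cases}
\end{equation}
For fixed $(i,l)$, the lattices $P_0(i,l),\dots,P_N(i,l)$ form a monotone chain. Hence the sequence
\[
0\longrightarrow\bigoplus_{r=0}^{N-1}(P_r\cap P_{r+1})\longrightarrow P\longrightarrow\Sigma\longrightarrow0
\]
is exact. Here the first map sends $x$ in the $r$-th summand to $(x,-x)\in P_r\oplus P_{r+1}$, and the second map is the sum.

Restrict the first map to $Q$, and let $Z=P/Q=\cone(Q\to P)$. The induced map $Z\to\Sigma$ is onto, with kernel
\[
J=\bigoplus_{r=0}^{N-1}(P_r\cap P_{r+1})/t^mP_r .
\]
This is a diagram of ordinary $R$-modules killed by $t^m$. So $t^m$ acts by zero on $J$, and hence on its derived reduction $\overline J\in\Ker_N(\cA)$.

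\smallskip\noindent\emph{Step 3: reduction modulo $t^N$.}
The entries of $P_N$ and $\Sigma$ are free, so their reductions are computed entrywise. Every generating arrow of $P_N$ is $t^N$ times an isomorphism. Thus all arrows of $\overline{P_N}$ vanish, and its part with $e=0$ is a direct summand equal to $\beta_N$. This gives a map
\[
\iota:\beta_N\longrightarrow\overline{P_N}\subseteq\overline P .
\]
By \eqref{eq:sigma}, the generating arrows of $\overline\Sigma$ that start at $e\ge0$ vanish, and the others are identities. Therefore
\[
\overline\Sigma=\Omega_N\oplus\Sigma',
\]
with $\Sigma'$ supported on $e>0$. The composite $\beta_N\xrightarrow{\iota}\overline P\to\overline\Sigma$ is the inclusion $\beta_N\subseteq\Omega_N$.

Now define
\[
L^0=\overline P,\qquad
L=\cone\big(\overline Q\oplus\beta_N\to\overline P\big)=\cone\big(\beta_N\to\overline Z\big).
\]
The graded pieces $\overline P$ and $(\overline Q\oplus\beta_N)[1]$ are decomposable. Let $g$ be the composite
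\[
L=\cone(\beta_N\to\overline Z)\longrightarrow\cone(\beta_N\to\overline\Sigma)=S_N^+\oplus\Sigma'\longrightarrow S_N^+ .
\]
The first arrow has fiber $\overline J$, so it is $m$-split by Lemma \ref{lem:calculus}(4). The second is a projection to a summand. Hence $g$ is $m$-split.

Finally, the restriction of $g$ to $L^0$ is the composite $\overline P\to\overline\Sigma\to\Omega_N\to S_N^+$. Its composite with $\kappa$ is null, since $\Omega\to S^+\xrightarrow{\kappa}\beta[1]$ are consecutive maps of an exact triangle.
\end{proof}

\begin{remark}
The diagrams $P_r$ are products of Rees modules. They lead from the constant diagram $P_0$ to a diagram that is semisimple modulo $t^N$, which is where $\beta_N$ can be inserted. There are $N$ steps, each with error $t^m$. The errors form the direct sum $J$ and do not accumulate. This is why the exponent is independent of $N$.
\end{remark}

\subsection{The inductive step}

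\begin{proof}[Proof of Theorem \ref{thm:directed}]
Let $\cC=\Dir(\cB;V_1,\dots,V_m)$, and suppose that $\bdim\cB\le d$ with constant $\delta$. Fix $N$. Choose a $\delta$-split morphism $h:K\to(\Delta_\cB)_N$ with $K$ of length at most $d$, and take $g:L\to S^+_N$ from Proposition \ref{prop:key}.

By Lemma \ref{lem:calculus}, the kernel $W=j_!(L\boxtimes K)$ has a filtration $W^0\to\dots\to W^{d+1}=W$ with decomposable graded pieces and with $W^0=j_!(L^0\boxtimes K^0)$. The morphism
\[
w=j_!(g\boxtimes h):W\longrightarrow j_!(S^+\boxtimes\Delta_\cB)_N
\]
is $(m+\delta)$-split. Using the triangle of Lemma \ref{lem:triangle}, define for $0\le p\le d+1$
\[
\widetilde K^p=(\Delta_\cC)_N\times_{j_!(S^+\boxtimes\Delta_\cB)_N}W^p
=\fib\big(W^p\to W\xrightarrow{\ \partial w\ }\Theta_N[1]\big).
\]
The projection $\widetilde K^{d+1}\to(\Delta_\cC)_N$ is a base change of $w$, so it is $(m+\delta)$-split.

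For $p\ge1$, the cone of $\widetilde K^{p-1}\to\widetilde K^p$ equals the cone of $W^{p-1}\to W^p$, which is decomposable. For $p=0$, recall that $\partial$ factors through $j_!(\kappa\boxtimes\id)$. So the map $W^0\to\Theta_N[1]$ factors through the image under $j_!$ of the K\"unneth product of the two maps
\[
L^0\longrightarrow\beta_N[1]\qquad\text{and}\qquad K^0\longrightarrow(\Delta_\cB)_N .
\]
The first is null by Proposition \ref{prop:key}. Hence $\widetilde K^0\simeq\Theta_N\oplus W^0$, which is decomposable.

Thus $\widetilde K^{d+1}$ has length at most $d+1$. As $m+\delta$ does not depend on $N$, we conclude that $\bdim\cC\le d+1$.
\end{proof}

\section{Wrapped Fukaya categories and Orlov's conjecture}\label{sec:fukaya}

In this section we deduce Theorem \ref{thm:main} and its corollaries. As in \cite{GPS}, we pass freely between Weinstein pairs and Weinstein sectors, both considered up to deformation. For a sector $X$ we write $\bW(X)=\Ind\Perf\cW(X)$. Inclusions of sectors induce compact functors. Grading and orientation data on subsectors are obtained by restriction.

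\subsection{Lefschetz fibrations}
We use the following results from the literature.

\begin{theorem}[{Giroux--Pardon \cite{GP}}]\label{thm:GP}
Every Weinstein domain of dimension $2n\ge2$ is deformation equivalent to the total space of a Lefschetz fibration over the disk whose fiber is a Weinstein domain of dimension $2n-2$.
\end{theorem}

For $n=1$ this is the presentation of a surface with boundary as a simple branched cover of the disk.

\begin{theorem}[{Ganatra--Pardon--Shende \cite[Section 1]{GPS}}]\label{thm:GPS}
The following hold for Weinstein sectors.
\begin{enumerate}
\item \emph{(K\"unneth formula.)} Products of Lagrangians give an equivalence $\bW(X)\otimes\bW(X')\simeq\bW(X\times X')$, compatible with inclusions of sectors.
\item \emph{(Gluing.)} Suppose that $X$ is the union of Weinstein sectors $X_1$ and $X_2$ meeting along a hypersurface with neighborhood $F\times T^*[-1,1]$, where $F$ is a Weinstein manifold. Then $\bW(X)$ is the pushout of $\bW(X_1)\leftarrow\bW(F)\to\bW(X_2)$.
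\item \emph{(Stop removal.)} For a Weinstein pair $(X,H)$, the category $\cW(X)$ is the quotient of $\cW(X,H)$ by the linking disks of the core of $H$. In particular, $\bW(X,H)\to\bW(X)$ has a fully faithful right adjoint.
\item \emph{(Thimbles.)} If $X$ is the total space of a Lefschetz fibration with Weinstein fiber $F$, then the thimbles form a full exceptional collection in $\cW(X,F)$.
\end{enumerate}
\end{theorem}

Let $\DD_{m+1}$ be the disk with $m+1$ stops. Then $\bW(\DD_{m+1})\simeq\cA$, and the equivalence can be chosen to send the arcs linking $m$ given stops to shifts of $D_1,\dots,D_m$; see \cite{HKK}. This lets us put the Fukaya--Seidel category in the form \eqref{eq:pushout}.

\begin{proposition}\label{prop:FS}
Let $X$ be the total space of a Lefschetz fibration with Weinstein fiber $F$ and $m\ge1$ critical points. Then $\bW(X,F)\simeq\Dir(\bW(F);V_1,\dots,V_m)$ for some proper objects $V_a$.
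\end{proposition}

\begin{proof}
We may assume that the critical values are distinct. The base is a disk with one stop. Choose $m$ disjoint properly embedded arcs, which cut off disjoint half-disks, each containing one critical value and not containing the stop.

This decomposes the sector $(X,F)$. The piece over the central region is $\DD_{m+1}\times F$. The piece $X_a$ over the $a$-th half-disk is the sector of a Lefschetz fibration with one critical point, so $\bW(X_a)\simeq\cV$ by Theorem \ref{thm:GPS}(4).

By Theorem \ref{thm:GPS}(1), we have $\bW(\DD_{m+1}\times F)\simeq\cA\otimes\bW(F)$. Up to a shift, the functor from $\bW(F)$ given by the $a$-th arc is $c\mapsto D_a\boxtimes c$. We absorb this shift into the compact functor $\phi_a:\bW(F)\to\bW(X_a)$ given by the other side of the arc. Theorem \ref{thm:GPS}(2) now identifies $\bW(X,F)$ with the pushout \eqref{eq:pushout} for $\cB=\bW(F)$.
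\end{proof}

\subsection{The bound for Weinstein pairs}
We prove the following stronger form of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:strong}
For every Weinstein pair $(X,H)$ with $\dim X=2n$, we have $\bdim\bW(X,H)\le n$.
\end{theorem}

\begin{proof}
First suppose that $H$ is empty, and argue by induction on $n$. If $n=0$, then $X$ is a finite set and $\bW(X)$ is a finite product of copies of $\cV$. Its identity kernel is a finite sum of products of compact objects, so $\bdim\bW(X)=0$.

If $n\ge1$, Theorem \ref{thm:GP} lets us assume that $X$ is the total space of a Lefschetz fibration with Weinstein fiber $F$. If there are no critical points, then $\bW(X)=0$ by Theorem \ref{thm:GPS}(3) and (4). Otherwise
\[
\bdim\bW(X)\ \le\ \bdim\bW(X,F)\ \le\ \bdim\bW(F)+1\ \le\ n .
\]
The first inequality follows from stop removal and Theorem \ref{thm:formal}(3). The second follows from Proposition \ref{prop:FS} and Theorem \ref{thm:directed}. The third is the induction hypothesis.

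For a general pair, join two copies of $X$ along $H$ by the handle $H\times T^*[-1,1]$. The result is a Weinstein manifold $\widetilde X$ of dimension $2n$ \cite{Avdek,Eliashberg}. It has an involution that exchanges the two copies and acts on the handle by $(h,q,p)\mapsto(h,-q,-p)$. Near the stop, we may take the grading and orientation data to be the product of data on $H$ with the data given by the cotangent fibers of $T^*[-1,1]$. They then extend to $\widetilde X$. By gluing, $\bW(\widetilde X)$ is the pushout of
\[
\bW(X,H)\longleftarrow\bW(H)\otimes\bW(T^*[-1,1])\longrightarrow\bW(X,H).
\]
The two functors differ by the action of the involution on the middle term. The involution acts only on the factor $\bW(T^*[-1,1])\simeq\cV$, so it acts by a shift. The identity on the first copy of $\bW(X,H)$ and a suitable shift on the second therefore define a compact functor $\bW(\widetilde X)\to\bW(X,H)$. The inclusion of the first copy is a compact section of it. Theorem \ref{thm:formal}(3) gives $\bdim\bW(X,H)\le\bdim\bW(\widetilde X)\le n$.
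\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Theorem \ref{thm:strong} with Theorem \ref{thm:formal}(1).
\end{proof}

\subsection{Coherent sheaves}
From now on $k=\CC$ and categories are $\ZZ$-graded. We write $\IndCoh(Y)=\Ind D^b\Coh(Y)$. The next lemma is a form of the familiar fact that an exceptional collection is determined by its restriction to an anticanonical divisor.

\begin{lemma}\label{lem:anticanonical}
Let $Y$ be a smooth connected projective variety with a full exceptional collection $E_1,\dots,E_m$, indexed so that $\Hom(E_a,E_b)=0$ for $a<b$. Let $D\subseteq Y$ be an anticanonical divisor, and put $V_a=E_a|_D$. Then
\[
\QCoh(Y)\simeq\Dir(\IndCoh(D);V_1,\dots,V_m).
\]
\end{lemma}

\begin{proof}
The scheme $D$ is projective and Gorenstein, and $V_a$ is perfect. So $V_a$ is both compact and proper in $\IndCoh(D)$.

Every $M\in\QCoh(Y)$ has a functorial tower $M=M_1\to\dots\to M_m\to0$ with $\fib(M_a\to M_{a+1})=U_a\otimes E_a$. Restricting this tower to $D$ defines an exact functor $\Psi$ from $\QCoh(Y)$ to the directed category. It sends $U\otimes E_a$ to $U\otimes T_a$, where
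\[
T_a=(V_a=\dots=V_a\to0\to\dots\to0)
\]
has $a$ nonzero terms. Every object of the source is an iterated extension of objects $U\otimes E_a$. Truncating towers shows that every object of the target is an iterated extension of objects $U\otimes T_a$. So it suffices to show that $\Psi$ is fully faithful on the objects $U\otimes E_a$.

From Definition \ref{def:dir},
\[
\Hom(U\otimes T_a,U'\otimes T_b)=
\begin{cases}
0,&a<b,\\
\Hom(U,U'),&a=b,\\
\Hom\big(U,U'\otimes\Hom_D(V_a,V_b)\big),&a>b.
\end{cases}
\]
It remains to see that $\Hom_Y(E_a,E_b)\to\Hom_D(V_a,V_b)$ is an isomorphism for $a>b$. Its fiber is $\Hom_Y(E_a,E_b\otimes\omega_Y)$, because $\cO(-D)\simeq\omega_Y$. By Serre duality this is a shift of $\Hom_Y(E_b,E_a)^*$, which vanishes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orlov}]
Consider the class of varieties $Y$ with $\bdim\IndCoh(Y)\le\dim Y$. It has property (1) by Theorem \ref{thm:strong}. It has property (2) by Lemma \ref{lem:anticanonical} and Theorem \ref{thm:directed}, since $\IndCoh(Y)=\QCoh(Y)$ for smooth $Y$. It has property (3) by Theorem \ref{thm:formal}(2) and the K\"unneth formula $\IndCoh(Y\times Y')\simeq\IndCoh(Y)\otimes\IndCoh(Y')$ \cite[Section 4.6]{Gaitsgory}.

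So this class contains $\mathfrak O$. For $Y\in\mathfrak O$, Theorem \ref{thm:formal}(1) gives $\Rdim D^b\Coh(Y)\le\dim Y$. The opposite inequality is \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surfaces}]
Let $D$ be a cycle of $s\ge1$ rational curves, where $s=1$ means an irreducible nodal curve. Lekili and Polishchuk \cite{LP} identify $D^b\Coh(D)$ with the derived wrapped Fukaya category of the $s$-punctured torus. Hence $D\in\mathfrak O$. Every smooth projective rational surface has a full exceptional collection \cite{OrlovBlowup}. Thus each $Y_i$ lies in $\mathfrak O$, and so does their product.
\end{proof}

\begin{remark}
We do not know whether $\bdim\QCoh(C)=1$ for a smooth projective curve $C$ of positive genus. By Theorem \ref{thm:formal}, a positive answer would give Orlov's conjecture for all products of curves.
\end{remark}

\end{document}
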